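\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{A continuum of blowup rates for smooth implosions of the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the blowup rates of smooth implosions of a polytropic gas need not be quantized. Let $d\geq5$ and let the adiabatic exponent $\gamma$ exceed an explicit threshold, which tends to $1$ as $d\to\infty$. For every $0<q\leq1/(\gamma-1)$ we construct a radial solution, with $C^\infty$ initial data and positive density, whose maximal density blows up like $|t|^{-q+o(1)}$. The solution is singular at a single point of space-time and continues past it without a shock. This range of $q$ is optimal for isolated radial singularities. More generally, we determine all Lipschitz laws that the central density can follow in logarithmic variables. The proof prescribes the parameters of a dynamic rescaling at the center and solves the equations in the radial direction. It uses no smooth self-similar profile and no spectral information.
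\end{abstract}

\section{Introduction}
We study the isentropic compressible Euler equations
\begin{equation}\label{euler}
\rho_t+\nabla\cdot(\rho\bu)=0\,,\qquad \rho(\bu_t+\bu\cdot\nabla\bu)+\nabla(\rho^\gamma/\gamma)=0\,,
\end{equation}
where $\rho(t):\R^d\to(0,\infty)$, $\bu(t):\R^d\to\R^d$ and $\gamma>1$. The sound speed is $c=\rho^{(\gamma-1)/2}$. Breakdown of smooth solutions goes back to Lax \cite{Lax} and Sideris \cite{Sid}, and we refer to \cite{Chr} for the formation of shocks. Our subject is implosion, in which the density itself becomes unbounded at a point. We place this point at $(x,t)=(0,0)$.

The system \eqref{euler} has a two-parameter group of scalings,
\begin{equation}\label{scaling}
(c,\bu)(x,t)\ \mapsto\ \frac{a_2}{a_1}\,(c,\bu)(a_1x,a_2t)\,,\qquad a_1,a_2>0\,,
\end{equation}
so dimensional analysis does not fix the blowup rate. A self-similar solution has the form
\begin{equation}\label{selfsim}
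(c,\bu)=|t|^{\beta-1}(\bar c,\bar\bu)\Big(\frac{x}{|t|^\beta}\Big)\,,\qquad \rho(0,t)\sim|t|^{-q}\,,\quad q=\frac{2(1-\beta)}{\gamma-1}\,,
\end{equation}
with a free exponent $\beta$. The radial profiles are described by Guderley's phase portrait \cite{Gud}. Continuous profiles exist for whole intervals of $\beta$ \cite{JT,Jen}, but in general they have only finite regularity on the sound cone that converges to the singularity. Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS1,MRRS2} discovered that the profile is $C^\infty$ along a discrete sequence of exponents, and used it to build implosions from smooth data. To our knowledge, all later constructions of smooth implosions at a point also give countably many rates for given $d$ and $\gamma$.

A similar picture is familiar for critical wave equations, where the continuum of rates in \cite{KST} comes from data of limited regularity on the light cone. This leads to a basic question. Does $C^\infty$ regularity of the data force the rate of an Euler implosion into a countable set?

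In this paper we show that it does not. We assume throughout that
\begin{equation}\label{range}
d\geq5\,,\qquad \gamma>\gamma_d:=\frac{d+2\sqrt d+2}{d-2\sqrt d}\,.
\end{equation}
By a \emph{punctured solution} we mean a radial solution of \eqref{euler} which, for some $T>0$, is $C^\infty$ with $\rho>0$ on
\[
\big(\R^d\times[-T,T]\big)\setminus\{(0,0)\}\,,
\]
and satisfies $(\rho,\bu)=(1,0)$ for $|x|\geq1$. Its data at time $-T$ are thus a $C_c^\infty$ perturbation of a constant state.

\begin{theorem}\label{thm1}
Assume \eqref{range} and let $q>0$. There exists a punctured solution with
\[
\rho(0,t)=|t|^{-q+o(1)}\quad\text{and}\quad\|\rho(t)\|_{L^\infty}=|t|^{-q+o(1)}\qquad\text{as }t\to0
\]
if and only if $q\leq1/(\gamma-1)$.
\end{theorem}

In the notation of \eqref{selfsim}, every $\beta\in[1/2,1)$ occurs. The central density can also follow laws that are far from a power.

\begin{theorem}\label{thm2}
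Assume \eqref{range} and let $f:[0,\infty)\to\R$ be Lipschitz. There exists a punctured solution with
\begin{equation}\label{law}
\log\rho(0,t)=f(y)+o(y)\,,\qquad y=\log\frac1{|t|}\,,\qquad\text{as }t\to0
\end{equation}
if and only if
\begin{equation}\label{cond}
\limsup_{y\to\infty}\frac{f(y)}{y}\leq\frac1{\gamma-1}\,.
\end{equation}
\end{theorem}

\begin{remark}
Taking $f(y)=\frac{y}{3(\gamma-1)}\big(2+\sin\log(1+y)\big)$ gives a smooth implosion for which $\log\rho(0,t)/\log|t|$ has no limit. In addition, all of our solutions satisfy the conservation laws for mass, momentum and energy across the singular point in the sense of distributions; see Section \ref{sec:blowup}.
\end{remark}

\begin{remark}
Since $\gamma_d\to1$, every $\gamma>1$ is covered in all large dimensions. For instance $\gamma_5<22$, $\gamma_{18}<3$ and $\gamma_{70}<5/3$. Our argument does not apply for $d\leq4$, because the invariant region of Proposition \ref{prop:global} requires $\sqrt d>2$. We make no claim about stability, or about which rates $q>1/(\gamma-1)$ occur when the singularity is not isolated in space-time.
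\end{remark}

\subsection{Literature review and main contributions}
After \cite{MRRS1}, smooth three-dimensional profiles were constructed for all $\gamma>1$ by Buckmaster-Cao-Labora-G\'omez-Serrano \cite{BCG}, and along a sequence of exponents for $\gamma=5/3$ by Shao-Wei-Wang-Zhang \cite{SWWZ}. Nonradial solutions converging to such profiles were obtained in \cite{CGSS}. Chen-Shkoller-Vicol \cite{CSV} found a sequence of smooth non-isentropic profiles with explicit exponents, whose pressure vanishes at the center. Instability of self-similar implosions is proved in \cite{CRS}, and continuation beyond an implosion is studied in \cite{CCSV}. In the smooth constructions the rate is inherited from a profile, and the regularity of the profile selects the exponent.

The closest result with an interval of rates is that of Jenssen \cite{Jen}. It gives three-dimensional self-similar flows, for all $\beta<1$ close to $1$, that blow up at one point and remain free of shocks afterwards. Those flows are constructed as continuous solutions. Theorem \ref{thm1} gives, in higher dimensions, an interval of rates with $C^\infty$ regularity on both the incoming and the outgoing sound cone, and it identifies the endpoint of the interval.

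Our proof has two steps. First, we take $r$ as the evolution variable and prescribe the density at $x=0$. We find an invariant region for the Mach number and two scale-invariant derivatives. It shows that \emph{every} smooth positive periodic function is the central density of a global smooth solution, however large its oscillation. Evolution in space is also the setting of Temple-Young \cite{TY} for time-periodic sound waves in one dimension. Riccati equations along characteristics are due to Lax \cite{Lax}, and invariant domains for gradient variables appear in \cite{Chen}; see \cite{CCW} for gradient bounds in radial flows. Our region contains a one-sided bound tied to scaling, in the spirit of the Aronson-B\'enilan estimate \cite{AB}.

Second, we choose the central density through a dynamic rescaling. Normalizing the rescaled solution at the origin, and reading the blowup law from the scaling parameters, is a device used for example in \cite{CHH,HNW}. Here the parameters are prescribed in advance, and they describe ever longer phases of collapse and rebound. In each phase the flow outside a small core is close to a solution that is linear in $r$. This is a degenerate case of Kidder's homogeneous compression \cite{Kid}, and it is the point $P_5$ of the phase portrait in \cite{MRRS1}. Near this solution, derivatives of all orders are damped in the outward direction at the same rate. That is the reason why no regularity is lost on the sound cone. The lengths of the phases and the motion of the core remain free, and they determine the blowup rate.

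\subsection{Notations}
We write $r=|x|$, $\bu=u\,x/r$, and
\[
\ell=\frac2{\gamma-1}\,,\qquad k=\sqrt d\,,\qquad\omega=\frac{d+\ell}{k}\,.
\]
Then $\rho=c^\ell$, and \eqref{range} becomes
\begin{equation}\label{range2}
k>2\,,\qquad0<\ell<\frac{k(k-2)}{2k+1}\,.
\end{equation}
In particular $\ell<k/2$. A solution is subsonic if $|u|<c$. Constants $C$, and those hidden in $\lesssim$ and $O(\cdot)$, depend only on $d$, $\gamma$ and $f$, unless a subscript indicates otherwise. They never depend on the truncation index $N$ introduced in Section \ref{sec:rescale}. We use the classical theory of symmetrizable hyperbolic systems \cite{Maj}: smooth data have a unique local smooth solution, signals travel at finite speed, and the solution continues as long as it stays in a compact set of states with bounded first derivatives.

\section{Radial evolution and normalization conditions}
In this section we rewrite \eqref{euler} as an evolution in $\log r$, solve it globally, and choose the data at the center.

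\subsection{Scale-invariant variables}
For radial flows, \eqref{euler} is equivalent to
\begin{equation}\label{riemann}
\big(\partial_t+(u\pm c)\partial_r\big)\Big(c\pm\frac u\ell\Big)=-\frac{(d-1)uc}{\ell r}\,.
\end{equation}
For $r>0$ we set
\[
s=\log r\,,\quad\kappa=\frac cr\,,\quad m=\frac u{\ell c}\,,\quad w=\kappa(1+m)\,,\quad z=\kappa(1-m)\,,
\]
\[
A=-\frac{w_s}\kappa\,,\quad B=-\frac{z_s}\kappa\,,\quad X=\frac1\kappa\partial_t+(1+\ell m)\partial_s\,,\quad Y=-\frac1\kappa\partial_t+(1-\ell m)\partial_s\,.
\]
The objects $m,A,B,X,Y$ are invariant under \eqref{scaling}, and $X+Y=2\partial_s$. In a subsonic flow both characteristic fields $X$ and $Y$ point toward larger $r$. Time reversal $(t,u)\mapsto(-t,-u)$ acts by
\begin{equation}\label{sym}
(X,w,A,m)\longleftrightarrow(Y,z,B,-m)\,,
\end{equation}
so each identity below has a mirror image. Equation \eqref{riemann} becomes
\begin{equation}\label{wz}
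Xw=-\kappa P(m)\,,\qquad Yz=-\kappa P(-m)\,,\qquad P(m)=1+(d+\ell)m+\ell m^2\,.
\end{equation}
The definitions give
\begin{equation}\label{ds}
\partial_s\log\kappa=-\frac{A+B}2\,,\qquad m_s=\frac{(1+m)B-(1-m)A}2\,,
\end{equation}
and therefore
\begin{equation}\label{comm}
[Y,\partial_s]=\mu\,\partial_s-\frac{A+B}2\,Y\,,\qquad\mu=\frac{(1-\ell)A+(1+\ell)B}2\,.
\end{equation}
We have $Yw=2w_s-Xw=\kappa(P(m)-2A)$. Adding and subtracting $Yz$, we obtain
\begin{equation}\label{Ym}
Y\log\kappa=(d+\ell)m-A\,,\qquad Ym=1-dm^2-(1-m)A\,.
\end{equation}
Next we differentiate the equation for $z$ in $s$ and use \eqref{comm}:
\[
YB=-B\,Y\log\kappa-(A+B)P(-m)-P'(-m)\,m_s+\mu B\,.
\]
With $E(m)=d+\ell-2+(d-\ell)m$, substitution of \eqref{ds} and \eqref{Ym} gives the Riccati equation
\begin{equation}\label{YB}
2YB=A\big[E(m)+(3-\ell)B\big]-B\big[E(m)+4-(1+\ell)B\big]\,.
\end{equation}
For $|m|\leq1/k$ we have $E(m)>k^2-k-2>0$.

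\subsection{Invariant region and global solutions}
The evolution is singular at $r=0$. We start it with the following lemma, which is proved in Appendix \ref{sec:lwp}.

\begin{lemma}\label{lem:local}
\textup{(a)} Let $c_0$ be smooth, positive and periodic. For some $r_0>0$ there is a smooth subsonic radial solution on $\{|x|\leq r_0\}\times\R$, with the same period, such that $c(0,t)=c_0(t)$.

\textup{(b)} For every sequence $(L_j)_{j\geq0}$ there exist $\xi_0\in(0,1]$ and $(L_j')_{j\geq0}$ with the following property. If a smooth subsonic radial solution on $\R^d\times[-\frac12,\frac12]$ satisfies $|\partial_t^j\log c(0,t)|\leq L_j$ for all $j$ and $t$, then $|\nabla_{x,t}^j(\log c,\bu)|\leq L_j'$ for $|x|\leq\xi_0$, $t=0$ and all $j$.
\end{lemma}

\begin{proposition}\label{prop:global}
There is $\delta_0>0$, depending only on $d$ and $\gamma$, such that the following holds with $H(m)=k+\delta_0-dm$. For every smooth, positive and periodic $c_0$ there is a smooth time-periodic radial solution on $\R^d\times\R$ with positive density and $c(0,t)=c_0(t)$. For $r>0$ it satisfies
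\begin{equation}\label{region}
|m|<\frac1k\,,\qquad0<A<H(-m)\,,\qquad0<B<H(m)\,.
\end{equation}
\end{proposition}

\begin{proof}
We first choose $\delta_0$. Define
\[
D=E+4-(1+\ell)H\,,\quad\Phi_1=E+(3-\ell)H-2d(1-m)\,,\quad\Phi_2=HD-2d(1-dm^2)\,.
\]
The functions $D$ and $\Phi_1$ are affine in $m$, with the positive slopes $2d+\ell(d-1)$ and $\ell(d-1)$. For $\delta_0=0$, condition \eqref{range2} gives
\[
D\Big(-\frac1k\Big)=(k-1)\Big(k-2-\ell\,\frac{2k+1}k\Big)>0\,,\qquad\Phi_1\Big(\frac1k\Big)=-(k-1)\Big(k-2-\frac\ell k\Big)<0\,.
\]
Fix $\delta_0>0$ so small that these signs persist. The quadratic $\Phi_2$ has leading coefficient $-\ell d(d-1)$, so it is concave. At $m=\pm1/k$ it equals $HD>0$. Hence
\begin{equation}\label{signs}
D>0\,,\qquad\Phi_1<0\,,\qquad\Phi_2>0\qquad\text{for }|m|\leq1/k\,.
\end{equation}

Continue the solution of Lemma \ref{lem:local}(a) in $r$ as long as it is smooth and subsonic. In that regime \eqref{wz} is a diagonal hyperbolic system with $s$ as the evolution variable. As $r\to0$ we have $(m,A,B)\to(0,1,1)$ uniformly in $t$, so \eqref{region} holds for small $r$. Suppose that it fails for the first time at $r=r_*$. For $r\leq r_*$ the non-strict inequalities hold, and $\ell<k/2$ gives
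\begin{equation}\label{speed}
\tfrac12\leq Xs\leq\tfrac32\,,\qquad\tfrac12\leq Ys\leq\tfrac32\,.
\end{equation}
Thus both characteristics arrive at $r=r_*$ from smaller radii.

Since $AE\geq0$, equation \eqref{YB} gives $YB\geq-CB$. Hence $B>0$ at $r_*$, and $A>0$ by \eqref{sym}. If $m=1/k$ at a point with $r=r_*$, then $Ym\geq0$ there, whereas \eqref{Ym} gives $Ym=-(1-m)A<0$. If $B=H(m)$ at such a point, then $Y(B-H(m))\geq0$, whereas \eqref{Ym}, \eqref{YB} and \eqref{signs} give
\[
2Y\big(B-H(m)\big)=A\,\Phi_1-\Phi_2<0\,.
\]
The remaining two cases follow from \eqref{sym}. So \eqref{region} holds wherever the solution exists.

By \eqref{ds}, $\kappa$ is bounded above and below on every bounded range of $s$. The first derivatives of $w$ and $z$ are bounded there by \eqref{region} and \eqref{wz}. The solution therefore extends to all $r$.
\end{proof}

By \eqref{ds}, \eqref{Ym} and \eqref{sym}, there is a constant $M\geq1$, depending only on $d$ and $\gamma$, such that all these solutions satisfy
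\begin{equation}\label{lip}
|X\log\kappa|\leq M\,,\quad|Y\log\kappa|\leq M\,,\quad-M\leq\partial_s\log\kappa\leq0\,,\quad\Big|\partial_t\frac1\kappa\Big|\leq M\,.
\end{equation}
The last bound uses $\kappa^{-1}\partial_t=X-(1+\ell m)\partial_s$.

\subsection{Dynamic rescaling and choice of the parameters}\label{sec:rescale}
Consider the dynamic rescaling
\[
(c,\bu)(x,t)=e^{S(\sigma)-\Psi(\sigma)}(\hat c,\hat\bu)\big(e^{-S(\sigma)}x,\sigma\big)\,,\qquad|dt|=e^{\Psi(\sigma)}|d\sigma|\,,
\]
with length scale $e^S$ and time scale $e^\Psi$. We impose the normalization $\hat c(0,\sigma)=1$. The parameters $S$ and $\Psi$ then determine the data at the center.

Let $f$ be Lipschitz and satisfy \eqref{cond}, and put
\[
F(y)=\min\Big\{\frac{f(y)}\ell\,,\ \frac y2-(1+y)^{2/3}\Big\}\,.
\]
Then $F$ is Lipschitz, and $F(y)=f(y)/\ell+o(y)$ by \eqref{cond}. Fix $\nu\in(0,\frac12]$ with $2\nu(1+\operatorname{Lip}F)\leq1/(4M)$. Divide $[0,\infty)$ into consecutive \emph{phases}
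\[
J_j=[\sigma_{j-1},\sigma_j]\,,\qquad\sigma_0=0\,,\qquad|J_j|=\big(1-(-1)^j\nu\big)(j+8)\,,\qquad j\geq1\,.
\]
Let $\Sigma=\{\sigma_j:j\geq0\}$ and $\chi(\sigma)=\chi_0(\dist(\sigma,\Sigma))$, where $0\leq\chi_0\leq1$ is smooth, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Define
\[
\Psi(0)=0\,,\quad S(0)=F(0)\,,\qquad\Psi'=(-1)^j\chi\,,\quad S'=e_j\chi\quad\text{on }J_j\,,
\]
where the constant $e_j$ is chosen so that $S(\sigma_j)=F(\nu\sigma_j)-\nu\sigma_j$. Since $\int_{J_j}\chi\geq|J_j|/2$, we have
\begin{equation}\label{slow}
|\Psi'|\leq1\,,\qquad|S'|\leq\frac1{4M}\,.
\end{equation}
Each higher derivative of $\Psi$ and $S$ is bounded, and both functions are constant near each $\sigma_j$. Summing over the phases gives $\sigma_j=j^2/2+O(j)$ and $\Psi(\sigma_j)=-\nu j^2/2+O(j)$. With the remaining time $\tau(\sigma)=\int_\sigma^\infty e^{\Psi}$, it follows that
\begin{equation}\label{asym}
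|\Psi+\nu\sigma|+|\log\tau+\nu\sigma|+|S-F(\nu\sigma)+\nu\sigma|\lesssim\sqrt{1+\sigma}\,.
\end{equation}
In particular $S\to-\infty$.

Set $T_*=\tau(0)$, and define $c_*$ on $(0,T_*]$ by $c_*(\tau(\sigma))=e^{S(\sigma)-\Psi(\sigma)}$. By \eqref{asym},
\begin{equation}\label{cstar}
\log c_*(e^{-y})=\frac{f(y)}\ell+o(y)\,,\qquad\int_0^{T_*}c_*^2\,dt=\int_0^\infty e^{2S-\Psi}d\sigma<\infty\,.
\end{equation}
The integral converges because $2S-\Psi\leq-2(1+\nu\sigma)^{2/3}+C\sqrt{1+\sigma}$.

We now stop after $N$ phases and reflect in time. Let $\tau_N=\tau(\sigma_N)$, $T_N=T_*-\tau_N$, and
\[
c_N(t)=c_*(|t|+\tau_N)\,,\qquad|t|\leq T_N\,.
\]
This function is constant near $0$ and near $\pm T_N$, so its $2T_N$-periodic extension is smooth. The \emph{$N$-th solution} is the solution given by Proposition \ref{prop:global} with $c_0=c_N$. For it we define $\sigma(t)\in[0,\sigma_N]$ by $\tau(\sigma)=|t|+\tau_N$, extended periodically, and we write $\Lambda(t)=e^{\Psi(\sigma(t))}$. Then $|dt|=\Lambda|d\sigma|$ and $|\Lambda'(t)|=|\Psi'|\leq1$.

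Fix a time $t_0$, translate it to $0$, and apply \eqref{scaling} with $a_1=e^{S(\sigma(t_0))}$ and $a_2=\Lambda(t_0)$. On the rescaled interval $[-\frac12,\frac12]$ we have $\frac12\leq\Lambda/\Lambda(t_0)\leq\frac32$. Hence the hypothesis of Lemma \ref{lem:local}(b) holds with a sequence $(L_j)$ independent of $t_0$ and $N$. With the resulting $\xi_0$ we put
\[
R(t)=\xi_0e^{S(\sigma(t))}\,,\qquad\zeta=\log\frac r{R(t)}\,,
\]
and we call $\{r\leq R(t)\}$ the \emph{core}. In the core, the rescaled $(\log c,\bu)$ and each of its derivatives are uniformly bounded. By scale invariance,
\begin{equation}\label{core}
c\lesssim c_N(t)\quad\text{for }r\leq R(t)\,,\qquad|X^jB|+|Y^jA|\leq C_j\quad\text{for }r=R(t)\,.
\end{equation}
Also $|\log(\Lambda\kappa)|\leq C$ for $r=R(t)$, so \eqref{lip} gives
\begin{equation}\label{outside}
-C(1+\zeta)\leq\log(\Lambda\kappa)\leq C\qquad\text{for }\zeta\geq0\,.
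\end{equation}

\begin{remark}
Here is the reason for this choice. By \eqref{comm}, each derivative applied to \eqref{YB} adds $\mu$ to its linear coefficient. On the sound cone of a self-similar solution $\mu$ is typically a positive constant, so the damping is exhausted after finitely many derivatives. We need $A$ and $B$ to be small on average. Condition \eqref{slow} makes the core move so slowly that characteristics cannot stay near it. Far from the core, the monotonicity in \eqref{region} forces $A$ and $B$ to be small.
\end{remark}

\section{Uniform estimates and blowup}
We prove estimates for the $N$-th solution that are uniform in $N$, and then pass to the limit. Let $r_1=\xi_0e^{S(0)}<1$ and
\[
\Omega=\{(r,t):\ R(t)\leq r<r_1\,,\ |t|\leq T_N\}\,.
\]
Since $R(\pm T_N)=r_1$, the set $\Omega$ does not meet the lines $t=\pm T_N$.

\subsection{$L^2$ estimate}
The momentum equation can be written as
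\begin{equation}\label{bern}
b_r+u_t=0\,,\qquad b=\tfrac12(u^2+\ell c^2)\,.
\end{equation}
For the radial evolution, this conservation law controls $c$ in $L^2_t$.

\begin{lemma}\label{lem:L2}
Every solution given by Proposition \ref{prop:global} satisfies, for all $r,\delta>0$ and $t_0\in\R$,
\[
\kappa(r,t_0)\lesssim\frac1\delta+\frac1{r^2}\int_{|t-t_0|\leq\delta}c_0(t)^2\,dt\,.
\]
\end{lemma}

\begin{proof}
Let $0\leq\phi\leq1$ be supported in $|t-t_0|\leq\delta$, with $\phi=1$ for $|t-t_0|\leq\delta/2$ and $|\phi'|\lesssim1/\delta$. Put $I(r)=\int\phi^2b\,dt$. By \eqref{bern} and the Cauchy-Schwarz inequality, $|I'|=2|\int\phi\phi'u\,dt|\lesssim\delta^{-1/2}I^{1/2}$. Hence $I(r)\lesssim I(0)+r^2/\delta$.

We may assume that $\kappa_0=\kappa(r,t_0)\geq2/\delta$. By \eqref{lip}, $\kappa(r,t)\geq\kappa_0/(1+M)$ for $|t-t_0|\leq1/\kappa_0$. Thus $I(r)\gtrsim r^2\kappa_0$, and the lemma follows.
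\end{proof}

Taking $\delta=T_1$ and using \eqref{cstar}, we find for the $N$-th solution
\begin{equation}\label{kappa}
\kappa\lesssim r^{-2}\qquad\text{for }r\leq1\,.
\end{equation}

\subsection{First order estimates along characteristics}
An \emph{arc} $\Gamma$ is a compact piece of an integral curve of $X$ or of $Y$. We let $\lambda$ be the parameter of the flow, so that $d\lambda=\kappa|dt|$, and we define
\[
|\Gamma|=\int_\Gamma d\lambda\,,\qquad K(\Gamma)=\int_\Gamma(A+B)\,d\lambda\,.
\]
We write $[h]_\Gamma$ for the absolute value of the difference of $h$ between the endpoints. Both $s$ and $t$ are monotone on an arc. By \eqref{speed} and \eqref{region}, $\frac12|\Gamma|\leq[s]_\Gamma\leq\frac32|\Gamma|$ and $K(\Gamma)\lesssim|\Gamma|$. Our goal is a sublinear bound for $K$. We first show that it follows from an upper bound for $\kappa$ with the sharp constant.

\begin{lemma}\label{lem:cost}
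Let $0<\eps\leq1$ and $t_*\in\R$. Suppose that on an arc $\Gamma$ the quantity $|t-t_*|$ ranges over $[a,a']\subset(0,\infty)$ and $\omega|t-t_*|\kappa\leq1+\eps$. Then
\[
K(\Gamma)\lesssim1+\eps\log(a'/a)\,.
\]
\end{lemma}

\begin{proof}
By \eqref{sym} we may consider arcs of $Y$. Let $\Gamma'$ be any such arc. By \eqref{YB}, \eqref{region} and \eqref{signs}, we have $2YB\leq CA-(\min D)B$, with the minimum taken over $|m|\leq1/k$. Integrating this inequality and the second identity in \eqref{Ym} gives
\[
K(\Gamma')\lesssim1+\int_{\Gamma'}A\,d\lambda\lesssim1+\int_{\Gamma'}(1-dm^2)\,d\lambda\,.
\]
By \eqref{wz},
\[
Y\log z=g(m):=\frac{(d-1)m}{1-m}+\ell m-1\,,\qquad g'\geq\ell\,,\qquad g(\pm1/k)=\pm\omega\,.
\]
Thus $\omega\mp g(m)\geq\ell(1/k\mp m)\geq\frac{\ell}{2k}(1-dm^2)$ for both signs. Moreover $[\log z]_{\Gamma'}\geq[\log\kappa]_{\Gamma'}-2$, since $|m|<\frac12$. We conclude that
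\begin{equation}\label{defect}
K(\Gamma')\lesssim3+\omega|\Gamma'|-[\log\kappa]_{\Gamma'}\,.
\end{equation}

We may assume $|\Gamma|>1$. Choose $a''$ so that the part of $\Gamma$ with $a\leq|t-t_*|\leq a''$ has length $1$. This part contributes $O(1)$ to $K(\Gamma)$. Let $\Gamma'$ be the rest, and let $\kappa''$ be the value of $\kappa$ at the junction. By \eqref{lip} we have $\kappa\leq e^M\kappa''$ on the first part, so $1\leq e^M\kappa''a''$. At the other end of $\Gamma'$ we have $\kappa\leq2/(\omega a')$. Therefore
\[
[\log\kappa]_{\Gamma'}\geq\log(a'/a'')-C\,,\qquad\omega|\Gamma'|\leq(1+\eps)\log(a'/a'')\,.
\]
Inserting these bounds in \eqref{defect} completes the proof.
\end{proof}

The sharp bound holds in the middle of a phase, far from the core.

\begin{lemma}\label{lem:sharp}
For every $\eps>0$ there is $\Theta=\Theta(\eps)\geq1$, independent of $N$, such that $\omega\Lambda\kappa\leq1+\eps$ at all points with $\zeta\geq\Theta$ and $\dist(\sigma,\Sigma)\geq\Theta$.
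\end{lemma}

\begin{proof}
Suppose that the claim fails with $\Theta=n$ for every $n$, at some point of some solution. Within $\sigma$-distance $n-1$ of that point we have $|\Lambda'|=1$. We apply a time translation, a scaling \eqref{scaling} and possibly a time reversal, and we rescale $\Lambda$ and $R$ accordingly. We can then assume that the point lies at $t=-1$, that $R(-1)=1$, and that $\Lambda=-t$ for $t<0$ with $|\log|t||\leq n-1$. By \eqref{slow}, \eqref{outside} and the monotonicity of $\kappa$ in $s$, the resulting solutions satisfy
\[
\kappa_n(s,t)\leq\frac C{|t|}\quad\text{for }|\log|t||\leq\min\{s,n-1\}\,,\qquad\kappa_n(s,-1)\geq\frac{1+\eps}\omega\quad\text{for }s\leq n\,.
\]
We have $|w_s|+|z_s|\lesssim\kappa$ and $|w_t|+|z_t|\lesssim\kappa^2$. Hence a subsequence of $(w_n,z_n)$ converges locally uniformly on $\{t<0,\ s>|\log|t||\}$. The two limits are nonnegative and nonincreasing in $s$. As $s\to\infty$ they converge pointwise to locally bounded functions $\bar w(t)$, $\bar z(t)$.

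Write \eqref{wz} as
\[
w_t+\kappa(\ell m+1)w_s=-\kappa^2P(m)\,,\qquad z_t+\kappa(\ell m-1)z_s=\kappa^2P(-m)\,.
\]
The right-hand sides are homogeneous quadratic polynomials in $(w,z)$. Integrate over $[s,s+1]\times I$, where $I\subset(-\infty,0)$ is a compact interval and $s$ is large. Since $\partial_sw_n\leq0$, the transport term of the first equation contributes at most
\[
C_I\int_I\big(w_n(s,t)-w_n(s+1,t)\big)\,dt
\]
in absolute value, and similarly for $z_n$. This tends to $0$ if we let first $n\to\infty$ and then $s\to\infty$. By dominated convergence, $(\bar w,\bar z)$ is a solution of \eqref{wz} on $t<0$ that is independent of $s$.

This solution has $\bar\kappa(-1)\geq(1+\eps)/\omega$, so $\bar\kappa>0$ for all $t<0$ by uniqueness for ODEs. Also $|\bar m|\leq1/k$. The identities \eqref{Ym} with $A=0$ read
\[
(1/\bar\kappa)'=(d+\ell)\bar m\,,\qquad\bar m'=-\bar\kappa(1-d\bar m^2)\,.
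\]
The first one shows that $\int_{-\infty}^{-1}\bar\kappa\,dt=\infty$. If $\bar m\not\equiv-1/k$, the second one then gives $\bar m\to1/k$ as $t\to-\infty$. But then $1/\bar\kappa\to-\infty$ as $t\to-\infty$, which is impossible. Therefore $(1/\bar\kappa)'=-\omega$. Since $1/\bar\kappa>0$ on $(-1,0)$, we obtain $\bar\kappa(-1)\leq1/\omega$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:K}
For every $\eps>0$ there is $C_\eps$, independent of $N$, such that every arc $\Gamma\subset\Omega$ whose smallest radius is $e^{s_0}$ satisfies
\[
K(\Gamma)\leq\eps|s_0|+C_\eps\,.
\]
\end{proposition}

\begin{proof}
Let $\eps\leq1$, and take $\Theta$ from Lemma \ref{lem:sharp}. First suppose that $t$ has one sign on $\Gamma$ and that $\sigma$ stays in one phase $J_j$. We claim that
\begin{equation}\label{phase}
K(\Gamma)\lesssim\Theta+\eps|J_j|\,.
\end{equation}
By \eqref{outside}, $d\lambda=\Lambda\kappa|d\sigma|\lesssim|d\sigma|$. So the parts of $\Gamma$ with $\dist(\sigma,\Sigma)\leq\Theta$ contribute $O(\Theta)$. On the remaining middle part, $\Lambda=|t-t_*|$ for some $t_*$, and $|d\log\Lambda|=|d\sigma|$.

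Let $\Gamma'$ be the subarc of the middle part between its first and last points with $\zeta\leq\Theta$, if there are any. At both endpoints of $\Gamma'$ we have $|\log(\Lambda\kappa)|\lesssim\Theta$ by \eqref{outside}. Using \eqref{lip} and then \eqref{slow}, we find
\[
[\sigma]_{\Gamma'}\leq[\log\kappa]_{\Gamma'}+C\Theta\leq2M[s]_{\Gamma'}+C\Theta\,,\qquad[s]_{\Gamma'}\leq[S]_{\Gamma'}+\Theta\leq\frac{[\sigma]_{\Gamma'}}{4M}+\Theta\,.
\]
Hence $[\sigma]_{\Gamma'}\lesssim\Theta$ and $K(\Gamma')\lesssim\Theta$. The rest of the middle part consists of at most two arcs on which $\zeta\geq\Theta$. By Lemmas \ref{lem:sharp} and \ref{lem:cost}, they contribute $O(1+\eps|J_j|)$. This proves \eqref{phase}.

Now let $\Gamma\subset\Omega$ be arbitrary. By \eqref{kappa} we have $\kappa\lesssim e^{-2s_0}$ on $\Gamma$, so the part with $|t|\leq e^{2s_0}$ has length $O(1)$. On the rest, $\tau(\sigma)\geq|t|\geq e^{2s_0}$, and \eqref{asym} gives $\sigma\lesssim1+|s_0|$. Only phases with $j\lesssim(1+|s_0|)^{1/2}$ occur there, each at most once for each sign of $t$. Summing \eqref{phase} over them yields
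\[
K(\Gamma)\lesssim\Theta(\eps)(1+|s_0|)^{1/2}+\eps(1+|s_0|)\,.
\]
The implicit constant is independent of $\eps$, so the proposition follows.
\end{proof}

\subsection{Higher order estimates}
Define $B_j=X^jB$ and $A_j=Y^jA$ for $j\geq0$.

\begin{proposition}\label{prop:high}
For every $j\geq0$ and $\eps>0$ there is $C_{j,\eps}$, independent of $N$, such that
\[
|A_j|+|B_j|\leq C_{j,\eps}\,r^{-\eps}\qquad\text{in }\Omega\,.
\]
\end{proposition}

\begin{proof}
By \eqref{sym} it suffices to treat $B_j$. We claim that for $j\geq1$
\begin{equation}\label{hier}
YB_j=\Big(-\frac{E(m)+4}2+\frac{3-\ell}2A+(1+\ell)B+j\mu\Big)B_j+Q_j\,,
\end{equation}
where $Q_j$ is a polynomial in $m,A,B_0,\dots,B_{j-1}$. Indeed, \eqref{comm} gives $[Y,X]=\mu X+(\mu-A-B)Y$, so
\[
YB_{j+1}=X(YB_j)+\mu B_{j+1}+(\mu-A-B)\,YB_j\,.
\]
By the mirror images of \eqref{Ym} and \eqref{YB}, both $Xm$ and $XA$ are polynomials in $m,A,B$. Hence \eqref{hier} follows from \eqref{YB} by induction.

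We prove the estimate by induction on $j$, for all $\eps$ at once. The case $j=0$ is \eqref{region}. Let $j\geq1$ and $\eps\leq\frac13$. Since $Q_j$ is a polynomial, the induction hypothesis gives $|Q_j|\leq C_{j,\eps}e^{\eps|s|}$ in $\Omega$.

Start from a point of $\Omega$ with $\log r=s$, and follow the field $-Y$ until the first parameter value $\lambda_1$ at which $r=R(t)$. This value is finite by \eqref{speed}, because $R$ has a positive minimum. The resulting arc lies in $\Omega$, and $|s(\lambda)|\leq|s|+\frac32\lambda$ on it. Since $E>0$, the coefficient of $B_j$ in \eqref{hier} is at most $-2+C_j(A+B)$. By Proposition \ref{prop:K}, its integral over the part $[0,\lambda]$ of the arc is at most $-2\lambda+\eps|s(\lambda)|+C_{j,\eps}$. We solve \eqref{hier} outward from the core and use \eqref{core}. At the starting point this gives
\[
|B_j|\leq C_{j,\eps}\Big(e^{-2\lambda_1+\eps|s(\lambda_1)|}+\int_0^{\lambda_1}e^{-2\lambda+2\eps|s(\lambda)|}\,d\lambda\Big)\leq C_{j,\eps}\,e^{2\eps|s|}\,.
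\]
As $\eps$ is arbitrary, the induction is complete.
\end{proof}

\subsection{Finite time blowup}\label{sec:blowup}
\begin{proof}[Proof of Theorem \ref{thm2}]
Assume \eqref{cond}. Let $\mathcal K$ be a compact subset of
\[
\mathcal U=\{|x|<r_1\,,\ |t|<T_*\}\setminus\{(0,0)\}\,.
\]
We show that $(\log c,\bu)$ and each of its derivatives are bounded on $\mathcal K$, uniformly for large $N$. There is $\eta>0$ such that every point of $\mathcal K$ has $|t|\geq\eta$ or $r\geq\eta$. If $|t|\geq\eta$, then $\sigma$ is bounded. If a point of the core has $r\geq\eta$, then $\sigma$ is again bounded, since $S\to-\infty$. At all core points of $\mathcal K$ the scaling parameters are therefore bounded, and Lemma \ref{lem:local}(b) gives the claim.

The other points of $\mathcal K$ lie in $\Omega$, and $r$ is bounded below on them by the same alternative. There $\kappa$ is bounded above by \eqref{kappa}. It is bounded below because \eqref{lip} and \eqref{outside} give
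\[
\frac1{\kappa(r,t)}\leq\frac1{\kappa(r_1,t)}\leq\frac1{\kappa(r_1,T_N)}+2MT_*\leq C\,.
\]
The algebra of polynomials in $m$, $A_j$, $B_j$ contains $X\log\kappa$ and $Y\log\kappa$. By \eqref{Ym}, \eqref{YB}, \eqref{hier} and \eqref{sym}, it is closed under $X$ and $Y$. Since $\partial_s=\frac12(X+Y)$ and $\partial_t=\kappa(X-(1+\ell m)\partial_s)$, Proposition \ref{prop:high} bounds all derivatives at these points.

A subsequence thus converges in $C^\infty_{\rm loc}(\mathcal U)$ to a radial solution with positive density and $c(0,t)=c_*(|t|)$. By \eqref{cstar} it satisfies \eqref{law}.

To extend it to $\R^d$, choose smooth radial data at $t=0$, with positive density, which agree with this solution for $r_1/5\leq r\leq4r_1/5$ and equal $(1,0)$ for $r\geq r_1$. They generate a smooth radial solution for $|t|\leq T$. If $T$ is small, finite speed of propagation shows that it agrees with our solution for $2r_1/5\leq r\leq3r_1/5$, and that it equals $(1,0)$ for $r\geq1$. Gluing the two along $r=r_1/2$ gives the required punctured solution.

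Conversely, let $(\rho,\bu)$ be any punctured solution. For $0<r<1$, integration of \eqref{bern} over $[r,1]\times[-T,T]$ gives
\[
\int_{-T}^Tb(r,t)\,dt=\int_{-T}^Tb(1,t)\,dt+\int_r^1\big(u(r',T)-u(r',-T)\big)\,dr'\,.
\]
The right-hand side stays bounded as $r\to0$. By Fatou's lemma,
\[
\int_{-T}^T\rho(0,t)^{\gamma-1}\,dt<\infty\,.
\]
Under \eqref{law}, this says that $\exp\big((\gamma-1)f(y)-y+o(y)\big)$ is integrable at infinity. If \eqref{cond} failed, then, since $f$ is Lipschitz, this function would exceed $1$ on infinitely many disjoint unit intervals. So \eqref{cond} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm2} with $f(y)=qy$. It remains to bound $c$ from above for the solution just constructed, where $p=q/\ell\in(0,\frac12]$. We only need to consider $r\leq r_1/2$.

By \eqref{core} and \eqref{outside}, the $N$-th solution satisfies $c\lesssim c_N(t)+r/\Lambda(t)$. We let $N\to\infty$ and use \eqref{asym} and \eqref{cstar} to obtain
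\[
c(r,t)\leq|t|^{-p+o(1)}+r\,|t|^{-1+o(1)}\,.
\]
This is the desired bound for $r\leq|t|^{1-p}$.

For larger $r$, put $\delta=r^{1/(1-p)}\geq|t|$. If $2\delta\geq T_*$, then $c\lesssim1$ by \eqref{kappa}. Otherwise we apply Lemma \ref{lem:L2} and let $N\to\infty$. For every $\eps>0$ this gives
\[
c(r,t)\lesssim\frac r\delta+\frac1r\int_0^{2\delta}c_*^2\,dt\leq C_\eps\,\delta^{-p-\eps}\leq C_\eps|t|^{-p-\eps}\,.
\]
When $p=\frac12$, we use here only that the integral in \eqref{cstar} is finite. Since $\rho=c^\ell$, we conclude that $\|\rho(t)\|_{L^\infty}=|t|^{-q+o(1)}$.
\end{proof}

Finally, we check the conservation laws across the origin. By \eqref{kappa}, our solutions satisfy $|u|\leq c\lesssim1/r$ near $x=0$, uniformly in time. The densities and fluxes of mass, momentum and energy are therefore $O(r^{-\ell-3})$. Cutting off a test function in $\{r\leq\eta\}$ produces an error $O(\eta^{d-4-\ell})$. This tends to $0$, because \eqref{range2} gives $\ell<k-2<d-4$.

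\appendix
\section{Local well-posedness at the center}\label{sec:lwp}
We prove Lemma \ref{lem:local}. In suitable variables the singular term is linear and has a good sign, so the usual energy method applies.

\paragraph{Symmetric form:}
Let $V=(V_1,V_2)=(\rho u,b)$, with $b$ as in \eqref{bern}. The map $(\rho,u)\mapsto V$ has Jacobian $u^2-c^2$. Along a level curve of $b$ we have $dV_1/du=\rho(1-u^2/c^2)$. Hence the map is a diffeomorphism from the set of subsonic states onto its image. The radial equations are
\begin{equation}\label{cons}
\partial_rV_1+\frac{d-1}rV_1=-\rho_t\,,\qquad\partial_rV_2=-u_t\,,
\end{equation}
or equivalently
\[
\partial_rV+\mathsf G(V)\partial_tV+\frac{d-1}r\begin{pmatrix}V_1\\0\end{pmatrix}=0\,,\qquad\mathsf G=\frac1{c^2-u^2}\begin{pmatrix}-u&\rho\\c^2/\rho&-u\end{pmatrix}\,.
\]
The diagonal matrix $\mathsf S=\operatorname{diag}(c^2,\rho^2)$ is a symmetrizer.

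\paragraph{Existence:}
For $\eta>0$, solve the time-periodic problem in $r\geq\eta$ with $V(\eta,t)=(0,\frac\ell2c_0(t)^2)$. We argue as long as $V$ stays in a fixed compact subsonic neighborhood of the range of these data. Let $\mathcal N(r)$ be the supremum of $|\partial_tV|$ over radii in $[\eta,r]$. Integration of \eqref{cons} gives
\begin{equation}\label{avg}
\frac{V_1(r,t)}r=-\int_{\eta/r}^1\theta^{d-1}\rho_t(\theta r,t)\,d\theta\,,
\end{equation}
and hence $|\partial_rV|\leq C\mathcal N$. In this appendix the constants also depend on the neighborhood and on the period, but not on $\eta$. Set
\[
\mathcal E_n(r)=\sum_{i=1}^n\int\mathsf S(V)\partial_t^iV\cdot\partial_t^iV\,dt\,,
\]
with the integral over one period. The singular term commutes with $\partial_t$. Its contribution to $\mathcal E_n'$ is $-\frac{2(d-1)}r\sum_i\int c^2(\partial_t^iV_1)^2dt\leq0$. The Moser commutator estimates \cite{Maj} therefore give $\mathcal E_n'\leq C_n\mathcal N\mathcal E_n$.

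Since $\|\partial_tV\|_\infty\leq C\mathcal E_2^{1/2}$, the solution exists and stays in the neighborhood on $[\eta,\eta+r_0]$. Here $r_0$ depends only on the period and on a bound for $\log c_0$ in $C^2$. Every $\mathcal E_n$ is bounded on this interval. By \eqref{cons} and \eqref{avg}, each $\partial_t^iV$ is Lipschitz in $r$, uniformly in $\eta$. A subsequence converges as $\eta\to0$ to a solution on $[0,r_0]$ that takes the prescribed values at $r=0$ and satisfies \eqref{avg} with $\eta=0$.

\paragraph{Smoothness at the center:}
Induction on the number of $r$-derivatives in \eqref{cons} and \eqref{avg} bounds all mixed derivatives of $V$ up to $r=0$, in terms of bounds for the derivatives of $\log c_0$. The same identities determine the Taylor series of $V$ at $r=0$ from $c_0$. They are invariant under $(r,V_1,V_2)\mapsto(-r,-V_1,V_2)$, so the series of $V_1$ is odd and that of $V_2$ is even. Thus $\rho$ and $u/r$ extend to smooth even functions of $r$. For such a function $h$, the function $h'(r)/r=\int_0^1h''(\theta r)\,d\theta$ is again smooth and even. It follows that $\rho$ and $\bu=(u/r)x$ are smooth in $(x,t)$, with bounds of the same kind. This proves (a).

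\paragraph{Local uniqueness and conclusion of the proof:}
Let $V$ be a solution as in (b). Multiply $\log c(0,t)$ by a fixed cutoff supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$, and extend it with period $1$. The construction above gives a solution $\widetilde V$ for these data on $r\leq r_0$. The radius $r_0$, the bounds for $\widetilde V$, and a bound $L$ for the eigenvalues of $\mathsf G(\widetilde V)$ depend only on $(L_j)$. The difference $U=V-\widetilde V$ vanishes for $r=0$, $|t|\leq\frac14$, and satisfies
\[
\Big|\partial_rU+\mathsf G(\widetilde V)\partial_tU+\frac{d-1}r\begin{pmatrix}U_1\\0\end{pmatrix}\Big|\leq C_{V,\widetilde V}\,|U|\,.
\]
We differentiate $\int_{|t|\leq1/4-Lr}\mathsf S(\widetilde V)U\cdot U\,dt$ in $r$. The boundary terms and the singular term are nonpositive, so Gronwall's inequality gives $U=0$ in this region. Statement (b) follows with $\xi_0=\min\{1,r_0,1/(8L)\}$.

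\begin{thebibliography}{99}

\bibitem{AB} D.~G. Aronson and P.~B\'enilan. R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\R^N$. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 288:A103--A105, 1979.

\bibitem{BCG} T.~Buckmaster, G.~Cao-Labora, and J.~G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. \emph{Forum Math. Pi}, 13:e6, 2025.

\bibitem{CCW} H.~Cai, G.~Chen, and T.-Y. Wang. Singularity formation for radially symmetric expanding wave of compressible Euler equations. arXiv:2001.06753.

\bibitem{CGSS} G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi, and G.~Staffilani. Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\R^3$. arXiv:2310.05325.

\bibitem{Chen} G.~Chen. Optimal time-dependent lower bound on density for classical solutions of 1-D compressible Euler equations. arXiv:1508.04337.

\bibitem{CCSV} J.~Chen, G.~Cialdea, S.~Shkoller, and V.~Vicol. A new class of Euler explosions. arXiv:2606.18152.

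\bibitem{CHH} J.~Chen, T.~Y. Hou, and D.~Huang. On the finite time blowup of the De Gregorio model for the 3D Euler equations. \emph{Comm. Pure Appl. Math.}, 74:1282--1350, 2021.

\bibitem{CSV} J.~Chen, S.~Shkoller, and V.~Vicol. Smooth and stable Euler implosions. arXiv:2605.00808.

\bibitem{Chr} D.~Christodoulou. \emph{The Formation of Shocks in 3-Dimensional Fluids}. European Mathematical Society, 2007.

\bibitem{CRS} S.~Cicortas, I.~Rodnianski, and E.~Sandine. Instability of self-similar implosions for the compressible Euler equations. arXiv:2611.07762.

\bibitem{Gud} G.~Guderley. Starke kugelige und zylindrische Verdichtungsst\"o{\ss}e in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse. \emph{Luftfahrtforschung}, 19:302--312, 1942.

\bibitem{HNW} T.~Y. Hou, V.~T. Nguyen, and Y.~Wang. $L^2$-based stability of blowup with log correction for semilinear heat equation. arXiv:2404.09410.

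\bibitem{Jen} H.~K. Jenssen. Amplitude blowup in compressible Euler flows without shock formation. arXiv:2501.09037.

\bibitem{JT} H.~K. Jenssen and C.~Tsikkou. Amplitude blowup in radial isentropic Euler flow. \emph{SIAM J. Appl. Math.}, 80:2472--2495, 2020.

\bibitem{Kid} R.~E. Kidder. Theory of homogeneous isentropic compression and its application to laser fusion. \emph{Nuclear Fusion}, 14:53--60, 1974.

\bibitem{KST} J.~Krieger, W.~Schlag, and D.~Tataru. Renormalization and blow up for charge one equivariant critical wave maps. \emph{Invent. Math.}, 171:543--615, 2008.

\bibitem{Lax} P.~D. Lax. Development of singularities of solutions of nonlinear hyperbolic partial differential equations. \emph{J. Math. Phys.}, 5:611--613, 1964.

\bibitem{Maj} A.~Majda. \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer, 1984.

\bibitem{MRRS1} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On the implosion of a compressible fluid I: Smooth self-similar inviscid profiles. \emph{Ann. of Math.}, 196:567--778, 2022.

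\bibitem{MRRS2} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On the implosion of a compressible fluid II: Singularity formation. \emph{Ann. of Math.}, 196:779--889, 2022.

\bibitem{SWWZ} F.~Shao, D.~Wei, S.~Wang, and Z.~Zhang. Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases. arXiv:2501.15701.

\bibitem{Sid} T.~C. Sideris. Formation of singularities in three-dimensional compressible fluids. \emph{Comm. Math. Phys.}, 101:475--485, 1985.

\bibitem{TY} B.~Temple and R.~Young. The nonlinear theory of sound. arXiv:2305.15623.

\end{thebibliography}
\end{document}
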